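\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{lma}{Lemma}
\newtheorem{prp}{Proposition}
\newtheorem{dfn}{Definition}
\newtheorem{rmk}{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\vt}{\vartheta}
\newcommand{\eps}{\varepsilon}

\title{Strong ill-posedness and non-existence below the enstrophy for the 2D Euler equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Smooth solutions of the incompressible Euler equations in the plane,
\begin{equation*}
\left\{\begin{array}{l}
\partial_t u+u\cdot\nabla u+\nabla P=0,\qquad \operatorname{div}u=0,\\[2mm]
u(0,\cdot)=u_0,
\end{array}\right.
\end{equation*}
keep the $L^2$ and $H^1$ norms of the velocity constant. We show that they control none of the norms in between. For every $0<s<1$ we prove norm inflation, with a loss of derivatives, in $H^s$, in $C^s$ and in all the spaces $W^{s,p}$.

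The growth comes from an angular oscillation that is unwound by a radial vortex. The oscillation has to carry far more vorticity than the vortex, so it cannot be treated as a passive perturbation. We control it by a Cauchy--Kovalevskaya argument in coordinates that follow the mean flow, uniformly in its frequency.

A gluing argument then shows that a generic datum in $H^s$ has exactly one weak solution with non-increasing energy, and that this solution leaves $H^s$ immediately. In H\"older spaces a fixed amount of regularity is missing at every positive time. For example, the solution can start in $C^{2/5}$ and never again belong to $C^{1/3}$.
\end{abstract}

\tableofcontents

\section{Introduction}

Two-dimensional ideal fluids are special because their vorticity is carried by the flow. This gives global smooth solutions, and it gives a second conserved quadratic quantity, the enstrophy, in addition to the energy. It is natural to ask what these two conservation laws say about velocities that have finite energy, infinite enstrophy and some fractional regularity.

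We consider the Euler equations in $\R^2$,
\begin{equation}\label{euler}
\left\{\begin{array}{l}
\partial_t u+u\cdot\nabla u+\nabla P=0,\qquad \operatorname{div}u=0,\\[2mm]
u(0,\cdot)=u_0.
\end{array}\right.
\end{equation}
In terms of the vorticity $\omega=\partial_1u_2-\partial_2u_1$ they read
\begin{equation}\label{vort}
\partial_t\omega+u\cdot\nabla\omega=0,\qquad u=\nabla^\perp\Delta^{-1}\omega,\qquad \nabla^\perp=(-\partial_2,\partial_1).
\end{equation}
Both $\|u\|_{L^2}$ and $\|\nabla u\|_{L^2}$ are conserved. The problem studied here is whether $\|u(t)\|_{H^s}$, for $0<s<1$, can be bounded for a short time in terms of $\|u_0\|_{H^s}$. Interpolation does not decide it, since it involves $\|\nabla u_0\|_{L^2}$. The same question can be asked in $C^s$.

We review what is known. All exponents refer to the velocity.
\begin{itemize}
\item \textbf{Well-posedness.} The equations are globally well-posed in $H^s$ for $s>2$, and solutions with vorticity in $L^1\cap L^\infty$ are unique \cite{MB,Yud}. Data in $H^1$ have global weak solutions that stay in $H^1$ \cite{DM,Lions}.

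\item \textbf{Critical spaces.} Strong ill-posedness in $H^2$ is due to Bourgain and Li \cite{BL}. For $C^1$ see \cite{BL2,EM}.

\item \textbf{Between the enstrophy and the critical space.} For $1<s<2$, C\'ordoba, Mart\'inez-Zoroa and O\.za\'nski \cite{CMO} proved norm inflation and an instantaneous gap loss of regularity. See also \cite{Jeong}. They let a radial vortex wind up an angular oscillation, an idea introduced for SQG in \cite{CM}. C\'ordoba, Lucas-Manch\'on and Mart\'inez-Zoroa \cite{CLM} developed this idea for the generalized SQG equations, and Chen, Miao and Xie \cite{CMX} recently used it to obtain a gap loss for SQG. In all these works the transported scalar has positive regularity.

\item \textbf{Three dimensions.} Here the range $0<s<1$ is known to be ill-posed. Bardos and Titi \cite{BT} showed loss of $C^s$ regularity, and Luo \cite{Luo} proved norm inflation in $H^s$ for $0<s<\frac52$. A continuous loss of Sobolev regularity is constructed in \cite{JMO}. These examples rely on a third component of the velocity.

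\item \textbf{Rough solutions in two dimensions.} Solutions may be discontinuous at $t=0$ in Besov spaces $B^s_{p,\infty}$ \cite{CS}. Convex integration produces weak solutions that do not conserve the energy \cite{Wie,GR}, and non-uniqueness for unbounded vorticity has been announced in \cite{Choi,HQSZ}. On the other hand, Galeati \cite{Gal} proved well-posedness for generic data in $L^2$. None of these results gives growth of the $H^s$ or $C^s$ norm along smooth solutions.
\end{itemize}
To our knowledge, norm inflation in the plane was not known for any $0<s<1$, either in $H^s$ or in $C^s$. We prove it in the whole range. Together with \cite{BL,CMO}, this shows that the only exponents $s\in[0,2]$ for which \eqref{euler} has an a priori bound in $H^s$ are $s=0$ and $s=1$.

\subsection{Notation}
\begin{itemize}
\item $B_R$ is the open ball of radius $R$ centered at the origin.

\item We use polar coordinates $(r,\alpha)$ with frame $(e_r,e_\alpha)$, and we write $r=e^y$. Primes denote derivatives in $y$, and subscripts $t,\tau,y,\alpha,\vt$ on scalar functions denote partial derivatives.

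\item If $g(y,\vt)=\sum_{j\in\mathbb Z}g_j(y)e^{ij\vt}$, then $\langle g\rangle=g_0$ is its mean in $\vt$.

\item Let $0<s<1$ and let $B$ be a ball or $\R^2$. We set
\[
[g]_{s,p;B}=\left\|\frac{g(x)-g(x')}{|x-x'|^{s+2/p}}\right\|_{L^p(B\times B)},\qquad \|g\|_{W^{s,p}(B)}=\|g\|_{L^p(B)}+[g]_{s,p;B},
\]
and we omit $B$ when it is $\R^2$. Thus $W^{s,2}=H^s$ and $W^{s,\infty}=C^s$. We will use the standard inequality
\begin{equation}\label{interp}
[g]_{s,p}\le C\|g\|_{L^p}^{1-s}\|\nabla g\|_{L^p}^{s}.
\end{equation}

\item A \emph{smooth solution} is a solution of \eqref{euler} in $C^1(\R;H^\infty)$, where $H^\infty=\bigcap_mH^m$. Every divergence-free $u_0\in H^\infty$ generates exactly one \cite{MB}.

\item The constants $C,c>0$ may depend on $s,\sigma,p$. Unless we say otherwise, they do not depend on the large parameters $M$ and $N$.
\end{itemize}

\subsection{Main results}

For $0<s<1$ and $1\le p\le\infty$ let
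\begin{equation}\label{sigma}
\kappa=\frac1{1-s+2/p},\qquad \sigma_p(s)=s-\frac{s(1-s)}{3-s+\kappa s}\in(0,s).
\end{equation}
In the Sobolev and H\"older cases,
\[
\sigma_2(s)=\frac{s(4-s)}{6-4s+s^2},\qquad \sigma_\infty(s)=\frac{s(2-s)}{3-3s+s^2}.
\]

\begin{thm}[Strong ill-posedness below the enstrophy]\label{T1}
Let $0<s<1$, $1\le p\le\infty$ and $\sigma_p(s)<\sigma\le s$. Given $t_*,\delta,K>0$, there is a smooth solution of \eqref{euler} such that
\[
\|u(0)\|_{W^{s,p}}\le\delta,\qquad [u(t_*)]_{\sigma,p;B_1}>K.
\]
If $p\ge2$, we may also require $\|u(0)\|_{L^2}\le\delta$.
\end{thm}

For rough data we work in the following large class of solutions.

\begin{dfn}
An \emph{admissible solution} with datum $u_0\in L^2$ is a divergence-free distributional solution $u\in C_w([0,\infty);L^2)$ of \eqref{euler} such that $\|u(t)\|_{L^2}\le\|u_0\|_{L^2}$ for all $t\ge0$.
\end{dfn}

For $2\le p\le\infty$, let $X^{s,p}$ be the closure in $L^2\cap W^{s,p}$ of the divergence-free fields in $H^\infty$. In particular, $X^{s,2}$ consists of all divergence-free fields in $H^s$.

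\begin{thm}[Non-existence below the enstrophy]\label{T2}
Let $0<s<1$ and $2\le p\le\infty$. For every $u_0$ in a dense $G_\delta$ subset of $X^{s,p}$ there is exactly one admissible solution $u$. It belongs to $C([0,\infty);L^2)$, it conserves the energy, and it has the following properties.
\begin{enumerate}
\item[(a)] There is a dense $G_\delta$ set of times $t>0$ at which $u(t)\notin W^{\sigma,p}$ for every $\sigma>\sigma_p(s)$.
\item[(b)] If $s<1-\frac1p$, then $u(t)\notin W^{s,p}$ for every $t>0$. If $p=\infty$, then $u(t)\notin C^\sigma$ for every $t>0$ and every $\sigma>\sigma_\infty(s)$.
\item[(c)] For every ball $B$ and every $T>0$, $u\notin L^\infty((0,T);W^{s,p}(B))$.
\end{enumerate}
\end{thm}

\begin{rmk}
We have $\sigma_\infty(\frac25)=\frac{16}{49}<\frac13$. Hence a datum that is more regular than the Onsager threshold for energy conservation \cite{CET} may generate a solution that is below this threshold at all positive times.
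\end{rmk}

\begin{rmk}
We do not claim that $\sigma_p(s)$ is optimal. In $H^s$ we obtain the loss at every positive time when $s<\frac12$, and on a dense $G_\delta$ set of times when $s\geq\frac12$. Parts (a) and (b) are proved with pieces placed further and further away. Part (c) shows that the non-existence itself is a local phenomenon.
\end{rmk}

\subsection{Sketch of the proof}

The discussion in this subsection is heuristic. We start, as in \cite{CLM}, from a radial vortex with vorticity $\omega_*$ and angular velocity $\Omega_*$, and from the pseudo-solution
\begin{equation}\label{pseudo}
\overline\omega=\omega_*(y)+NA\,e^{-y^2}\cos\big(N\alpha-Nt\,\Omega_*(y)\big).
\end{equation}
At time $t$ the oscillation has frequency about $N(1+|t|)$ and its vorticity has size $NA$. Its velocity therefore has size $A/(1+|t|)$, and the $W^{s,p}$ norm of this velocity is about
\[
AN^s(1+|t|)^{s-1}.
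\]
Since $s<1$, this is largest at $t=0$. So we start at time $t=-M$, with $M$ large, and let the vortex unwind the oscillation. This is the mechanism of Orr \cite{Orr}. If $AN^s\sim M^{1-s}$, the norm of the whole velocity goes from $1$ at $t=-M$ to $M^{1-s}$ at $t=0$. A rescaling makes the initial norm small and the time short.

\subsubsection{Differences with the case of positive vorticity regularity}

In \cite{CLM} the velocity of the oscillation is small in the Lipschitz norm, and an energy estimate shows that the solution stays near the pseudo-solution. That regime is of no use here. If $NA\lesssim1$, then $AN^s\lesssim1$ and the oscillation never exceeds the vortex in $W^{s,p}$. We need $NA\sim(NM)^{1-s}\gg1$, and two difficulties follow.
\begin{itemize}
\item Near $t=0$ the oscillation is a family of thin parallel jets, which is unstable at a rate comparable to $NA$. An energy estimate for the error loses a factor $e^{CNAM}$.
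\item The oscillation changes the mean angular velocity by about $A^2$. This moves the phase in \eqref{pseudo} by about $NA^2M$, which is large for small $s$. So \eqref{pseudo} need not even be close to the solution.
\end{itemize}
To deal with the second difficulty, we make the phase an unknown and let it follow the exact mean flow. To deal with the first one, we note that a disturbance of radial frequency $\xi\le N$ only grows at a rate $A\xi$. This is a loss of one derivative with a small coefficient that does not depend on $N$, and analytic data can afford it. We will find an exact system for the profile, the mean flow and the derivative of the phase in which every term has this form. The cancellation that makes this possible is that the mean flow is driven by the derivative of the Reynolds stress, see \eqref{I3}. We solve the system for $|t|\le M$ when $A=\eps M^{-2}$ and $N\geq M^2$.

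Several ingredients come from earlier work. Coordinates that follow the mean flow were used by Bedrossian and Masmoudi \cite{BM} for small perturbations of the Couette flow. Unmixing was used for norm inflation, in three dimensions and in spaces of negative order, by Luo \cite{Luo2}. The feedback of large oscillations on their own phase was studied by Cheverry \cite{Che}. The use of analytic norms to pass through an unstable singular limit appears, for instance, in Grenier \cite{Gre}. The gluing of distant pieces follows \cite{CM,CLM,CMO}, and the combination of weak-strong stability with Baire's theorem is the one used in \cite{Lions,Gal}.

\subsection{Outline of the paper}

Subsection \ref{s:tech} contains the estimates for the velocity of an oscillation in analytic norms. In Subsection \ref{s:pseudo} we correct the pseudo-solution to an exact solution and compute its norms. Theorem \ref{T1} is proved in Subsection \ref{s:proof}, and Theorem \ref{T2} in Section \ref{s:non}.

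\section{Strong ill-posedness}

Throughout this section $M\ge40$ and $N\ge M^2$ are integers. The radial vortex has velocity $r\Omega_*e_\alpha$, where
\[
\Omega_*=\frac1{(1+r^2)^2},\qquad \Omega_*'=-\frac{4r^2}{(1+r^2)^3},\qquad \omega_*=\Omega_*'+2\Omega_*=\frac{2(1-r^2)}{(1+r^2)^3}.
\]
As functions of $y$, these are holomorphic and bounded, with bounded derivatives, in $|\operatorname{Im}y|\le\frac12$. For real $y$,
\begin{equation}\label{shear}
|\Omega_*'(y)|\ge c\,e^{-4|y|}.
\end{equation}

\subsection{Technical lemmas}\label{s:tech}

We first compute the velocity of an oscillation. In the variables $(y,\alpha)$,
\begin{equation}\label{polar}
\Delta\psi=r^{-2}(\psi_{yy}+\psi_{\alpha\alpha}),\qquad \nabla^\perp\psi=r^{-1}(-\psi_\alpha e_r+\psi_ye_\alpha).
\end{equation}
For $k\neq0$, the stream function of $\omega_k(y)e^{ik\alpha}$ is therefore $\psi_k(y)e^{ik\alpha}$, with
\begin{align*}
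\psi_k(y)&=-\frac1{2|k|}\int_\R e^{-|k||h|}e^{2(y+h)}\omega_k(y+h)\,dh,\\
\psi_k'(y)&=-\frac12\int_\R\operatorname{sgn}(h)\,e^{-|k||h|}e^{2(y+h)}\omega_k(y+h)\,dh.
\end{align*}
Let $F(y,\vt)$ be a profile, let $\Phi(y)$ be a real phase, and put $q=\Phi'$. We apply these formulas to the non-radial part of
\[
NF(y,\vt),\qquad \vt=N(\alpha-\Phi(y)).
\]
After the change of variable $h\mapsto h/N$, its stream function is given by
\begin{equation}\label{psi}
\psi=N^{-1}r^2\phi(y,\vt),\qquad \psi_\alpha=r^2\phi_\vt(y,\vt),\qquad \psi_y=r^2\chi(y,\vt).
\end{equation}
Here $\phi_0=\chi_0=0$ and, for $j\ne0$,
\begin{equation}\label{phichi}
\begin{aligned}
\phi_j(y)&=-\frac1{2|j|}\int_\R E_j(y,h)F_j\Big(y+\frac hN\Big)dh,\\
\chi_j(y)&=-\frac12\int_\R\operatorname{sgn}(h)E_j(y,h)F_j\Big(y+\frac hN\Big)dh,\\
E_j(y,h)&=\exp\Big(-|j||h|+\frac{2h}N-ij\int_0^hq\Big(y+\frac{h'}N\Big)dh'\Big).
\end{aligned}
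\end{equation}
The phase enters \eqref{phichi} only through its derivative $q$.

On a function of $(y,\vt)$, the physical derivatives $\partial_y$ and $\partial_\alpha$ act as $\partial_y-Nq\partial_\vt$ and $N\partial_\vt$. Hence \eqref{polar} and \eqref{psi} give
\begin{align}
\chi&=N^{-1}(\phi_y+2\phi)-q\phi_\vt,\label{I1}\\
F-\langle F\rangle&=\phi_{\vt\vt}-q\chi_\vt+N^{-1}(\chi_y+2\chi).\label{I2}
\end{align}
Multiply \eqref{I2} by $N\phi_\vt$ and take the mean. By \eqref{I1} and an integration by parts,
\[
-Nq\langle\phi_\vt\chi_\vt\rangle=\langle(N\chi-\phi_y-2\phi)\chi_\vt\rangle=\langle(\phi_{y\vt}+2\phi_\vt)\chi\rangle.
\]
We obtain
\begin{equation}\label{I3}
N\langle\phi_\vt F\rangle=(\partial_y+4)\langle\phi_\vt\chi\rangle.
\end{equation}
There is no factor $N$ on the right-hand side.

We now introduce the analytic norms. Fix $c_0\in(0,\frac12)$ with $c_0\sup_{|\operatorname{Im}y|\le1/2}|\Omega_*''|\le\frac14$. For $0<\rho\le1$ let
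\[
\Sigma_\rho=\Big\{y\in\mathbb C:|\operatorname{Im}y|<\frac{c_0\rho}M\Big\},\qquad w(y)=e^{-8|\operatorname{Re}y|}.
\]
If the coefficients $g_j$ are holomorphic in $\Sigma_\rho$, we define
\[
|g|_\rho=\sum_{j\in\mathbb Z}e^{\rho|j|}\sup_{\Sigma_\rho}\frac{|g_j|}{w},\qquad \|g\|_\rho=|g|_\rho+M^{-1}|g_y|_\rho+|g_\vt|_\rho.
\]
Functions of $y$ alone are included as the case in which only $g_0$ is present. For $0<\rho'<\rho\le1$ we have
\begin{equation}\label{cauchy}
|g\tilde g|_\rho\le|g|_\rho|\tilde g|_\rho,\qquad \|g\|_{\rho'}\le\frac C{\rho-\rho'}|g|_\rho.
\end{equation}
The first inequality holds because $w\le1$. The second one follows from Cauchy's estimate on discs of radius $c_0(\rho-\rho')/M$, on which $w$ varies by a bounded factor, and from $|j|e^{-(\rho-\rho')|j|}\le(\rho-\rho')^{-1}$.

\begin{lma}\label{L:vel}
Let $0<\rho\le1$, $|t|\le M$ and $q=t\Omega_*'+Q(y)$, with $\|Q\|_\rho\le\frac14$. Let $g$ be any of the functions $\phi$, $\phi_\vt$, $\chi$ defined by \eqref{phichi}. Then
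\[
\|g\|_\rho\le C\|F\|_\rho.
\]
If $\tilde g$ corresponds to another such pair $(\tilde F,\tilde Q)$, then
\[
\|g-\tilde g\|_\rho\le C\big(\|F-\tilde F\|_\rho+\|F\|_\rho\|Q-\tilde Q\|_\rho\big).
\]
Moreover, $g$ depends continuously on $t$ in the norm $\|\cdot\|_\rho$.
\end{lma}

\begin{proof}
The paths of integration in \eqref{phichi} are horizontal, so they stay in $\Sigma_\rho$. Since $\Omega_*'$ is real on the real axis, the choice of $c_0$ gives
\[
|\operatorname{Im}q|\le\tfrac12,\qquad |q'|\le CM\qquad\text{in }\Sigma_\rho.
\]
As $w(y+h/N)\le e^{8|h|/N}w(y)$ and $N\ge40$, it follows that
\[
\big(|E_j|+M^{-1}|\partial_yE_j|\big)\,w\Big(y+\frac hN\Big)\le C(1+|j||h|)e^{-|j||h|/4}w(y).
\]
The integral in $h$ of the right-hand side is at most $Cw(y)/|j|$. Therefore
\[
\sup_{\Sigma_\rho}\frac{|g_j|}w\le\frac C{|j|}\sup_{\Sigma_\rho}\frac{|F_j|}w,\qquad
\sup_{\Sigma_\rho}\frac{|g_j'|}{Mw}\le\frac C{|j|}\Big(\sup_{\Sigma_\rho}\frac{|F_j|}w+\sup_{\Sigma_\rho}\frac{|F_j'|}{Mw}\Big).
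\]
Summing in $j$ gives the first estimate.

The function $g$ is linear in $F$. To compare $Q$ and $\tilde Q$, we differentiate $E_j$ along the segment that joins them, on which the bounds above remain valid. This yields
\[
\big(|E_j-\tilde E_j|+M^{-1}|\partial_y(E_j-\tilde E_j)|\big)\,w\Big(y+\frac hN\Big)\le C\|Q-\tilde Q\|_\rho(1+|j||h|)^2e^{-|j||h|/4}w(y),
\]
and we conclude as before. A change of $t$ is handled in the same way, since only sup norms of the change in $q$ and $q'$ were used.
\end{proof}

The next lemma is the abstract Cauchy--Kovalevskaya theorem of Nirenberg and Nishida \cite{Nir,Nis}. We include the proof because we need its constants to be universal.

\begin{lma}\label{L:CK}
Let $(Y_\rho)_{0<\rho\le1}$ be Banach spaces with $Y_\rho\subset Y_{\rho'}$ and $\|\cdot\|_{\rho'}\le\|\cdot\|_\rho$ for $\rho'<\rho$. Let $Z^0\in Y_1$, and let $\mathcal B_\rho$ be the closed ball in $Y_\rho$ with center $Z^0$ and radius $\frac14$. Suppose that, for all $\rho'<\rho$, the map $\mathcal F:[-1,1]\times\mathcal B_\rho\to Y_{\rho'}$ is continuous and satisfies
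\[
\|\mathcal F(\tau,Z)\|_{\rho'}\le\frac\eta{\rho-\rho'},\qquad \|\mathcal F(\tau,Z)-\mathcal F(\tau,\tilde Z)\|_{\rho'}\le\frac\eta{\rho-\rho'}\|Z-\tilde Z\|_\rho,
\]
where $\eta\le\frac1{64}$. Then the problem $Z_\tau=\mathcal F(\tau,Z)$, $Z(0)=Z^0$, has a solution in $C([-1,1];\mathcal B_{1/2})\cap C^1([-1,1];Y_{1/4})$.
\end{lma}

\begin{proof}
By symmetry we consider $0\le\tau\le1$. Define $Z^{n+1}(\tau)=Z^0+\int_0^\tau\mathcal F(\tau',Z^n(\tau'))\,d\tau'$ and
\[
d_n(\tau,\rho)=\tfrac34+2^{-n-2}-\rho-\tfrac\tau4,\qquad D_n=\{(\tau,\rho):d_n(\tau,\rho)>0\}.
\]
We claim that
\begin{equation}\label{CKind}
\|Z^{n+1}(\tau)-Z^n(\tau)\|_\rho\le\frac{\eta(16\eta)^n}{d_n(\tau,\rho)}\qquad\text{on }D_n.
\end{equation}
For $n=0$ this follows from the first hypothesis. Assume it for all indices $m\le n$. On $D_{m+1}$ we have $d_m\ge2^{-m-3}$, so the $m$-th increment is at most $8\eta(32\eta)^m$ there. These numbers add up to at most $16\eta\le\frac14$. Hence $Z^n(\tau)$ and $Z^{n+1}(\tau)$ belong to $\mathcal B_\rho$ whenever $(\tau,\rho)\in D_{n+1}$.

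Take $(\tau,\rho)\in D_{n+1}$. At each time $\tau'\le\tau$ we use the second hypothesis with the radii $\rho$ and $\rho+\frac12d_{n+1}(\tau',\rho)$. We get
\[
\|Z^{n+2}(\tau)-Z^{n+1}(\tau)\|_\rho\le\int_0^\tau\frac{4\eta^2(16\eta)^n}{d_{n+1}(\tau',\rho)^2}\,d\tau'\le\frac{\eta(16\eta)^{n+1}}{d_{n+1}(\tau,\rho)},
\]
which proves \eqref{CKind}. Every $D_n$ contains $[0,1]\times\{\frac12\}$. So $Z^n$ converges in $C([0,1];\mathcal B_{1/2})$, and the limit solves the integral equation in $Y_{1/4}$.
\end{proof}

\subsection{From the pseudo-solution to an exact solution}\label{s:pseudo}

Let $A=\eps M^{-2}$, where $\eps\in(0,1)$ is a small absolute constant to be chosen. We look for a solution whose vorticity and mean angular velocity are
\begin{equation}\label{ansatz}
\omega=\omega_*(y)+NA\,F\big(t,y,N(\alpha-\Phi(t,y))\big),\qquad \Omega=\Omega_*(y)+A\,b(t,y),
\end{equation}
with
\[
\Phi(t,y)=\int_0^t\Omega(t',y)\,dt',\qquad q=\Phi_y=t\Omega_*'+Q(t,y).
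\]
The pseudo-solution \eqref{pseudo} corresponds to $F=e^{-y^2}\cos\vt$ and $b=Q=0$. We take these values at $t=0$ and let the three unknowns evolve by
\begin{equation}\label{system}
\left\{\begin{array}{l}
F_t=A\big(\phi_\vt F_y-(\phi_y+2\phi)F_\vt\big)+N^{-1}\omega_*'\phi_\vt,\\[2mm]
b_t=A(\partial_y+4)\langle\phi_\vt\chi\rangle,\\[2mm]
Q_t=Ab_y.
\end{array}\right.
\end{equation}
Here $\phi$ and $\chi$ are given by \eqref{phichi}. The mean $\langle F\rangle$ and the function $b$ describe the same radial flow. It is important to keep both as unknowns, because expressing either one through the other would cost a factor $N$ or a second derivative.

\begin{lma}\label{L:prof}
There are absolute constants $\eps$ and $M_0$ such that, for $M\ge M_0$ and $N\ge M^2$, the system \eqref{system} has a solution on $[-M,M]$ with
\begin{equation}\label{ball}
\|F-e^{-y^2}\cos\vt\|_{1/2}+\|b\|_{1/2}+\|Q\|_{1/2}\le\tfrac14.
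\end{equation}
This solution is real for real $y$ and $\vt$.
\end{lma}

\begin{proof}
Let $Y_\rho$ be the space of triples $Z=(F,b,Q)$ that are real for real arguments, with $b$ and $Q$ independent of $\vt$. Its norm is $\|F\|_\rho+\|b\|_\rho+\|Q\|_\rho$. The datum $Z^0=(e^{-y^2}\cos\vt,0,0)$ satisfies $\|Z^0\|_1\le C$. In the time variable $\tau=t/M$ the system is $Z_\tau=\mathcal F(\tau,Z)$, with
\[
\mathcal F=\Big(\eps\,\phi_\vt\frac{F_y}M-\eps\,\frac{\phi_y+2\phi}M F_\vt+\frac MN\omega_*'\phi_\vt,\quad \eps\,\frac{(\partial_y+4)\langle\phi_\vt\chi\rangle}M,\quad\eps\,\frac{b_y}M\Big).
\]
This map preserves reality. Take $M_0\ge1/\eps$, so that $M/N\le\eps$.

Each factor in $\mathcal F$ contains at most one derivative of $F$, $b$, $\phi$, $\phi_\vt$ or $\chi$, and each derivative in $y$ comes with $M^{-1}$. By Lemma \ref{L:vel} and the product estimate in \eqref{cauchy}, for $Z,\tilde Z\in\mathcal B_\rho$,
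\[
|\mathcal F(\tau,Z)|_\rho\le C\eps,\qquad |\mathcal F(\tau,Z)-\mathcal F(\tau,\tilde Z)|_\rho\le C\eps\|Z-\tilde Z\|_\rho,
\]
where $C$ is independent of $\eps$, $\rho$, $M$ and $N$. The second estimate in \eqref{cauchy} now gives the hypotheses of Lemma \ref{L:CK} with $\eta=C\eps$. It remains to fix $\eps$ so that $\eta\le\frac1{64}$.
\end{proof}

From now on $\eps$ is fixed, $M\geq M_0$, and $y$ is real. Define the velocity
\begin{equation}\label{vel}
v=v_{rad}+v_{osc},\qquad v_{rad}=r\Omega\,e_\alpha,\qquad v_{osc}=Ar\,(-\phi_\vt e_r+\chi e_\alpha),
\end{equation}
where $\phi_\vt$ and $\chi$ are evaluated at $\vt=N(\alpha-\Phi)$.

\begin{lma}\label{L:point}
For $|t|\le M$,
\[
|v_{rad}|+(1+r)|\nabla v_{rad}|\le\frac C{(1+r)^3},\qquad |v_{osc}|\le\frac{CA}{(1+|t|)(1+r)^3},\qquad |\nabla v_{osc}|\le\frac{CNA}{(1+r)^8}.
\]
\end{lma}

\begin{proof}
By \eqref{ball}, $A(|b|+|b_y|)\le CAMw\le Cw$. Hence $|\Omega|+|\Omega_y|\le C(1+r)^{-4}$, which gives the first bound.

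By \eqref{ball} and Lemma \ref{L:vel},
\[
|F|+|\phi_\vt|+|\chi|+M^{-1}\big(|\phi_{y\vt}|+|\chi_y|\big)\le Cw.
\]
We differentiate \eqref{I1} in $\vt$, use \eqref{I2}, and recall that $N\ge M^2$. This gives
\[
|\chi_\vt+q\phi_{\vt\vt}|\le\frac{Cw}M,\qquad |\phi_{\vt\vt}-q\chi_\vt|\le Cw.
\]
Since $|q|\le CM$, we deduce first that $(1+q^2)|\phi_{\vt\vt}|\le Cw$, and then that
\begin{equation}\label{decay}
|\phi_{\vt\vt}|+|\chi_\vt|\le\frac{Cw}{1+|q|}.
\end{equation}
The functions $\phi_\vt$ and $\chi$ have mean zero in $\vt$, so they also satisfy \eqref{decay}. By \eqref{shear} and $|Q|\le\frac14$, we have $1+|q|\ge c(1+|t|)e^{-4|y|}$. Thus
\[
|v_{osc}|\le\frac{CA\,re^{-4|y|}}{1+|t|},
\]
which implies the second bound. Finally, by \eqref{decay},
\[
|\nabla v_{osc}|\le CA\Big(|\phi_\vt|+|\chi|+|\phi_{y\vt}|+|\chi_y|+N(1+|q|)\big(|\phi_{\vt\vt}|+|\chi_\vt|\big)\Big)\le CNAw.\qedhere
\]
\end{proof}

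\begin{lma}\label{L:exact}
The field $v$ is the restriction to $[-M,M]$ of a smooth solution of \eqref{euler}, and its vorticity is the function $\omega$ in \eqref{ansatz}.
\end{lma}

\begin{proof}
The last equation in \eqref{system} gives $\Phi_y=t\Omega_*'+Q$, as required. So $v_{osc}=A\nabla^\perp\psi$ with $\psi$ as in \eqref{psi}. In particular $v_{osc}$ is divergence free, and its curl is $NA(F-\langle F\rangle)$.

The mean of the first equation in \eqref{system} is $\langle F\rangle_t=A(\partial_y+2)\langle\phi_\vt F\rangle$. By \eqref{I3}, the second equation is $b_t=NA\langle\phi_\vt F\rangle$. Since $b$ and $\langle F\rangle$ vanish at $t=0$, we obtain
\[
(\partial_y+2)b=N\langle F\rangle.
\]
Hence $\operatorname{curl}v_{rad}=(\partial_y+2)\Omega=\omega_*+NA\langle F\rangle$, and $\operatorname{curl}v=\omega$.

We now check the vorticity equation for $r>0$. Since $\Phi_t=\Omega$,
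\[
\partial_t\omega+v_{rad}\cdot\nabla\omega=NAF_t.
\]
On the other hand, by \eqref{I1},
\begin{align*}
v_{osc}\cdot\nabla\omega&=A\chi\,N^2AF_\vt-A\phi_\vt\big(\omega_*'+NA(F_y-NqF_\vt)\big)\\
&=NA^2\big((\phi_y+2\phi)F_\vt-\phi_\vt F_y\big)-A\omega_*'\phi_\vt.
\end{align*}
By \eqref{system}, the two expressions add up to zero.

By Lemma \ref{L:point}, $v$ is Lipschitz in $\R^2$ and tends to zero at infinity, and $\omega$ is bounded in $L^1\cap L^\infty$. So $v$ is given by the Biot--Savart law. Since $\omega$ and $v\omega$ are bounded, \eqref{vort} holds in the sense of distributions across the origin as well. Finally,
\[
\omega(0)=\omega_*+NA\,e^{-(\log r)^2}\cos N\alpha\in H^\infty,\qquad v(0)\in L^2,
\]
so $v(0)\in H^\infty$. By Yudovich's uniqueness theorem \cite[Chapter 8]{MB}, $v$ is the smooth solution with this datum.
\end{proof}

The following proposition collects what is needed in the rest of the paper.

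\begin{prp}\label{P}
Let $0<s<1$, let $M$ be a large integer and let $N=\lceil M^{(3-s)/s}\rceil$. There is a smooth solution $v$ with the following properties, for all $1\le p\le\infty$ and $0<\sigma\le s$.
\begin{enumerate}
\item[(i)] For $|t|\le M$, $\ \|v(t)\|_{L^p}\le C\ $ and $\ [v(t)]_{s,p}\le C\big(\frac{M}{1+|t|}\big)^{1-s}$.
\item[(ii)] For $|t|\le1$, $\ [v(t)]_{\sigma,p;B_2}\ge cM^{\sigma(3-s)/s-2}$.
\item[(iii)] For $|t|\le M$, $\ |\nabla v(t,x)|\le CN(1+|x|)^{-4}$.
\end{enumerate}
\end{prp}

\begin{proof}
We have $N\ge M^2$, so the previous lemmas apply. Lemma \ref{L:point} gives (iii) and the bound in $L^p$. Together with \eqref{interp}, it also gives
\[
[v(t)]_{s,p}\le C+CAN^s(1+|t|)^{s-1}.
\]
Since $AN^s\le CM^{1-s}$, this proves (i).

For (ii), fix a nonzero function $0\le\beta\in C_c^\infty(-\frac12,\frac12)$ and let
\[
\zeta=\beta(y)\cos\big(N(\alpha-\Phi(t,y))\big).
\]
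This function is supported in $B_{5/3}$. For $|t|\le1$ we have $|q|\le C$, so $|\zeta|+N^{-1}|\nabla\zeta|\le C$. By \eqref{ball}, $\langle F\cos\vt\rangle\ge\frac12e^{-1/4}-\frac14>0$ on the support of $\beta$. The radial function $\omega_*$ is orthogonal to $\zeta$, and hence
\[
\int\omega\zeta\,dx\ge cNA.
\]
Let $v^\flat$ be a mollification of $v(t)$ at scale $1/N$. By the definition of the seminorm,
\[
\|v-v^\flat\|_{L^p(B_{5/3})}+N^{-1}\|\nabla v^\flat\|_{L^p(B_{5/3})}\le CN^{-\sigma}[v]_{\sigma,p;B_2}.
\]
Therefore
\[
cNA\le\int\zeta\operatorname{curl}v^\flat\,dx-\int(v-v^\flat)\cdot\nabla^\perp\zeta\,dx\le CN^{1-\sigma}[v]_{\sigma,p;B_2}.
\]
So $[v]_{\sigma,p;B_2}\ge cAN^\sigma$, which is (ii).
\end{proof}

\subsection{Proof of the strong ill-posedness}\label{s:proof}

For $\lambda>0$, $0<\ell\le\frac12$ and $0\le m\le M$, the field
\begin{equation}\label{scaled}
v^{\lambda,\ell,m}(t,x)=\lambda\ell\,v\Big(\lambda t-m,\frac x\ell\Big)
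\end{equation}
is again a smooth solution. By scaling and Proposition \ref{P},
\begin{align}
\|v^{\lambda,\ell,m}(0)\|_{W^{s,p}}&\le C\lambda\ell^{1/\kappa}\Big(\frac M{1+m}\Big)^{1-s},\qquad \|v^{\lambda,\ell,m}(0)\|_{L^2}\le C\lambda\ell^2,\label{up}\\
[v^{\lambda,\ell,m}(t)]_{\sigma,p;B_{2\ell}}&\ge c\lambda\ell^{1/\kappa}\ell^{s-\sigma}M^{\sigma(3-s)/s-2}\qquad\text{if }|\lambda t-m|\le1.\label{low}
\end{align}

\begin{proof}[Proof of Theorem \ref{T1}]
Take $u=v^{\lambda,\ell,M}$ with $\lambda=M/t_*$, and define $\ell$ by $\lambda\ell^{1/\kappa}=\mu$. We first fix $\mu>0$, independently of $M$, so small that \eqref{up} gives $\|u(0)\|_{W^{s,p}}\le\delta$.

We then let $M\to\infty$. We have $\ell=(\mu t_*/M)^\kappa\to0$, and \eqref{low} gives
\begin{equation}\label{growth}
[u(t_*)]_{\sigma,p;B_1}\ge c\mu(\mu t_*)^{\kappa(s-\sigma)}M^{e},\qquad e=1-s-(s-\sigma)\Big(\frac{3-s}s+\kappa\Big).
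\end{equation}
By \eqref{sigma}, $e>0$ exactly when $\sigma>\sigma_p(s)$. So the right-hand side exceeds $K$ for large $M$. If $p\ge2$, then also $\|u(0)\|_{L^2}\le C\mu\ell^{1+s-2/p}\to0$.
\end{proof}

\begin{rmk}
Read forward in time from $t=0$, the solution of Proposition \ref{P} shows how both conservation laws can hold while the $H^s$ norm changes by a large factor. The enstrophy of the oscillation moves from frequency $N$ to frequency $NM$, and its energy is handed to the vortex.
\end{rmk}

\section{Non-existence of solutions}\label{s:non}

In this section $0<s<1$ and $2\le p\le\infty$ are fixed, and $X=X^{s,p}$. We will show that the growth of Theorem \ref{T1} can be added to any smooth solution, and that it survives small changes of the datum in $L^2$.

The first lemma is the classical weak-strong stability estimate, see \cite[Section 4.4]{Lions}.

\begin{lma}\label{L:ws}
Let $V\in C^1([0,T];H^3)$ be divergence free and satisfy $\partial_tV+V\cdot\nabla V+\nabla P=E$, with $E\in L^1((0,T);L^2)$. Then every admissible solution $u$ satisfies
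\[
\sup_{[0,T]}\|u-V\|_{L^2}\le\Big(\|u_0-V(0)\|_{L^2}+\int_0^T\|E\|_{L^2}\,dt\Big)\exp\int_0^T\|\nabla V\|_{L^\infty}\,dt.
\]
\end{lma}

\begin{proof}
We test the equation for $u$ with $V$, and use the energy inequality for $u$ and the energy identity for $V$. For $W=u-V$ this gives
\[
\|W(t)\|_{L^2}^2\le\|W(0)\|_{L^2}^2+2\int_0^t\big(\|\nabla V\|_{L^\infty}\|W\|_{L^2}^2+\|E\|_{L^2}\|W\|_{L^2}\big)\,dt'.
\]
Gr\"onwall's lemma finishes the proof.
\end{proof}

\begin{lma}\label{L:lsc}
Let $B$ be a ball or $\R^2$. The seminorm $[\,\cdot\,]_{\sigma,p;B}$ is lower semicontinuous on $L^2(B)$. Moreover, let $I$ be compact, let $V\in C(I;L^2(B))$, and suppose that $[V(t)]_{\sigma,p;B}>K$ for all $t\in I$. Then there is $\delta>0$ such that $[g]_{\sigma,p;B}>K$ whenever $\|g-V(t)\|_{L^2(B)}\le\delta$ for some $t\in I$.
\end{lma}

\begin{proof}
For the first claim, pass to an almost everywhere convergent subsequence and use Fatou's lemma if $p<\infty$, or the pointwise bound if $p=\infty$. Consequently $\{g:[g]_{\sigma,p;B}>K\}$ is open. It contains the compact set $V(I)$, and hence a neighborhood of it.
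\end{proof}

The next lemma says that distant solutions hardly interact.

\begin{lma}\label{L:far}
Let $u^0,\dots,u^J$ be smooth solutions, let $x_i=(iR,0)$, and let $u_R$ be the smooth solution with datum $\sum_{i=0}^Ju^i(0,\cdot-x_i)$. For every $i$, every $T>0$ and every ball $B$,
\begin{equation}\label{far1}
\lim_{R\to\infty}\ \sup_{0\le t\le T}\|u_R(t,\cdot+x_i)-u^i(t)\|_{L^2(B)}=0.
\end{equation}
Moreover,
\begin{equation}\label{far2}
\limsup_{R\to\infty}\|u_R(0)-u^0(0)\|_X\le CJ^{1/p}\max_{i\ge1}\|u^i(0)\|_{W^{s,p}}+CJ^{1/2}\max_{i\ge1}\|u^i(0)\|_{L^2}.
\end{equation}
\end{lma}

\begin{proof}
Apply Lemma \ref{L:ws} to $V=\sum_iu^i(t,\cdot-x_i)$. Its Lipschitz norm is bounded independently of $R$, and its error is
\[
E=\sum_{i\ne j}u^i(t,\cdot-x_i)\cdot\nabla u^j(t,\cdot-x_j).
\]
The functions $u^i(t)$ vanish at infinity and $\nabla u^j(t)\in L^2$. By dominated convergence, $E\to0$ in $L^1((0,T);L^2)$. Also, for $j\ne i$, the translate $u^j(t,\cdot+x_i-x_j)$ tends to zero in $L^2(B)$. This convergence is uniform in $t\in[0,T]$, because $u^j([0,T])$ is compact in $L^2$. This proves \eqref{far1}.

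If finitely many fixed functions in $L^p$ are translated apart, the $L^p$ norm of their sum tends to the $\ell^p$ norm of their individual norms. For $p=\infty$ this holds for functions that vanish at infinity. We apply this to the functions $u^i(0)$ on $\R^2$ and to their difference quotients on $\R^2\times\R^2$, and we obtain \eqref{far2}.
\end{proof}

\begin{lma}\label{L:dense}
Let $\bar u$ be a smooth solution, let $\delta>0$ and let $n\ge1$ be an integer. Each of the following properties is satisfied by some smooth solution $u$ with $\|u(0)-\bar u(0)\|_X\le\delta$.
\begin{enumerate}
\item[(a)] Given $t_*>0$ and $\sigma\in(\sigma_p(s),s]$, we have $[u(t_*)]_{\sigma,p}>n$.
\item[(b)] Assume that $s<1-\frac1p$ and $\sigma=s$, or that $p=\infty$ and $\sigma\in(\sigma_\infty(s),s]$. Then $[u(t)]_{\sigma,p}>n$ for all $t\in[\frac1n,n]$.
\item[(c)] Given a ball $B$, we have $[u(t)]_{s,p;B}>n$ for some $t\in(0,\frac1n)$.
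\end{enumerate}
\end{lma}

\begin{proof}
(a) Use Lemma \ref{L:far} with $u^0=\bar u$ and with $u^1$ given by Theorem \ref{T1}. Take $R$ large and apply Lemma \ref{L:lsc} on $B_1$.

\medskip
(b) One solution of the form \eqref{scaled} is large only for a short time, so we use many of them. Let $\lambda=M/n$ and define $\ell$ by $M^{1/p}\lambda\ell^{1/\kappa}=\mu$. Consider the solutions $v^{\lambda,\ell,m}$ for all integers $m$ with $M/n^2\le m\le M$. There are $J\le M$ of them. By \eqref{up},
\[
J^{1/p}\|v^{\lambda,\ell,m}(0)\|_{W^{s,p}}\le Cn^2\mu,\qquad J^{1/2}\|v^{\lambda,\ell,m}(0)\|_{L^2}\le C\mu M^{\frac12-\frac1p}\ell^{1+s-\frac2p}.
\]
We fix $\mu\le1/n$ so that the first quantity is much smaller than $\delta$. Since $\kappa\ge\frac12$, we have $\ell\le M^{-1/2}$. So the second quantity is at most $CM^{-s/2}$.

For each $t\in[\frac1n,n]$, the integer $m=\lceil\lambda t\rceil$ is in our range and $|\lambda t-m|\le1$. If $\sigma=s$, the lower bound \eqref{low} equals $c\mu M^{1-s-1/p}$. If $p=\infty$, it equals the right-hand side of \eqref{growth} with $t_*=n$. In both cases it exceeds $n$ for large $M$.

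Fix such an $M$ and apply Lemma \ref{L:far} to $\bar u$ and these $J$ solutions. For large $R$, the conclusion follows from Lemma \ref{L:lsc} on $B_{2\ell}$, used for each $m$ on the interval $\{t\in[0,n]:|\lambda t-m|\le1\}$.

\medskip
(c) We now keep $M$ fixed and concentrate the solution at a point. First fix $\mu$ small in terms of $\delta$. Then use Proposition \ref{P} (ii) to fix $M$ so that
\begin{equation}\label{fixM}
\mu\,[v(0)]_{s,p;B_2}>n.
\end{equation}
Let $\ell\to0$ and $\lambda=\mu\ell^{-1/\kappa}\to\infty$, and put $t_\ell=M/\lambda$. Let $z(t)$ be the trajectory of $\bar u$ that starts at the center of $B$, and set
\[
W(t,x)=v^{\lambda,\ell,M}(t,x-z(t)),\qquad V=\bar u+W.
\]
Let $u$ be the smooth solution with datum $V(0)$. By \eqref{up}, $\|u(0)-\bar u(0)\|_X\le\delta$ for small $\ell$.

In the rest of the proof, constants may depend on $M$ and $\bar u$. The field $V$ solves \eqref{euler} with the error
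\[
E=\big(\bar u-\bar u(t,z(t))\big)\cdot\nabla W+W\cdot\nabla\bar u.
\]
By Proposition \ref{P} (i) and (iii), on $[0,t_\ell]$ we have
\[
\|E\|_{L^2}\le C\big\||x-z(t)|\nabla W\big\|_{L^2}+C\|W\|_{L^2}\le C\lambda\ell^2,\qquad \|\nabla V\|_{L^\infty}\le C\lambda.
\]
Lemma \ref{L:ws} then gives $\|u(t_\ell)-V(t_\ell)\|_{L^2}\le C\ell^2$. Therefore the rescaled field
\[
g_\ell(x)=\frac{u(t_\ell,z(t_\ell)+\ell x)-\bar u(t_\ell,z(t_\ell))}{\lambda\ell}
\]
satisfies $\|g_\ell-v(0)\|_{L^2(B_2)}\le C/\lambda\to0$. For small $\ell$ we have $t_\ell<\frac1n$ and $z(t_\ell)+B_{2\ell}\subset B$. By scaling, \eqref{fixM} and Lemma \ref{L:lsc},
\[
[u(t_\ell)]_{s,p;B}\ge\mu\,[g_\ell]_{s,p;B_2}>n.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
For a smooth solution $\bar u$ and $T,\delta>0$, let
\[
\mathcal N(\bar u,T,\delta)=\Big\{u_0\in X:\ \|u_0-\bar u(0)\|_{L^2}\exp\int_0^T\|\nabla\bar u\|_{L^\infty}\,dt<\delta\Big\}.
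\]
This is an open subset of $X$ that contains $\bar u(0)$. By Lemma \ref{L:ws}, every admissible solution that starts in it stays within distance $\delta$ of $\bar u$ in $L^2$ on $[0,T]$.

\medskip
\emph{Existence and uniqueness.} Let $\mathcal U_n$ be the union of the sets $\mathcal N(\bar u,n,\frac1n)$ over all smooth solutions $\bar u$. It is open and dense in $X$. Let $u_0\in\bigcap_n\mathcal U_n$, and choose smooth solutions $u^n$ with $u_0\in\mathcal N(u^n,n,\frac1n)$. Then $u^k(0)\to u_0$ in $L^2$. For fixed $n$ and large $k$ we thus have $u^k(0)\in\mathcal N(u^n,n,\frac1n)$, and so
\[
\sup_{0\le t\le n}\|u^k(t)-u^n(t)\|_{L^2}\le\frac1n.
\]
Hence $(u^k)$ is a Cauchy sequence in $C([0,T];L^2)$ for every $T$. Its limit $u$ is a weak solution with datum $u_0$ that conserves the energy. Any admissible solution with datum $u_0$ is within $\frac1n$ of $u^n$ on $[0,n]$ for all $n$, and therefore equals $u$.

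\medskip
\emph{Loss of regularity.} Consider the countable family of properties given by Lemma \ref{L:dense}, in which $n$ is a positive integer, $t_*$ is rational, $\sigma$ is rational or equal to $s$, and $B$ has rational center and radius. Suppose that a smooth solution $\bar u$ has one of these properties. By Lemma \ref{L:lsc}, there are $T$ and $\delta$ such that every admissible solution starting in $\mathcal N(\bar u,T,\delta)$ has the same property. The union of these neighborhoods is open, and it is dense by Lemma \ref{L:dense}.

We intersect these countably many sets with $\bigcap_n\mathcal U_n$. By Baire's theorem the result is a dense $G_\delta$ subset of $X$. Let $u$ be the solution generated by a datum in this set. Since $u\in C([0,\infty);L^2)$, all the functions $t\mapsto[u(t)]_{\sigma,p;B}$ are lower semicontinuous.

For each rational $\sigma\in(\sigma_p(s),s]$, the set of times $t>0$ with $[u(t)]_{\sigma,p}=\infty$ is therefore a $G_\delta$ set. It contains all positive rationals. Intersecting over $\sigma$, and using that the spaces $W^{\sigma,p}$ decrease as $\sigma$ increases, we obtain (a).

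Part (b) follows from Lemma \ref{L:dense} (b) by letting $n\to\infty$.

Finally, given $B$, $T$ and $n>1/T$, the seminorm $[u(t)]_{s,p;B}$ exceeds $n$ at some time in $(0,T)$. By lower semicontinuity it exceeds $n$ on an open set of times. This proves (c).
\end{proof}

\end{document}
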